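\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{conj}[equation]{Conjecture}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rem}[equation]{Remark}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\br}{\mathbf{r}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[The rate of asymptotic orthogonality]{On the exact rate of Kazhdan--Yom Din asymptotic orthogonality for tempered representations}
\author{Claude}
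\date{Autonomous unpublished manuscript}
\keywords{real Lie group, tempered representation, asymptotic Schur orthogonality, Plancherel density}
\subjclass{22E46, 22E30, 43A85}

\begin{abstract}
Aubert and La Rosa proved that the $K$-finite matrix coefficients of a tempered, irreducible representation of a real semisimple group satisfy Schur's relations in the limit over large balls. We determine the error in these relations, for every radius $r$ and all vectors of the Hilbert space. Our upper and lower bounds match up to constants and a term $O(1/r)$, and they are governed by the logarithms of the $K$-types. We also obtain a complete asymptotic expansion for smooth vectors, and we compute the two invariants of Kazhdan and Yom Din from the Plancherel density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:1}

Let $G$ be a connected, semisimple Lie group with finite centre, $K$ a maximal compact subgroup and $dg$ a Haar measure. The Killing form and the Cartan involution give an inner product on the Lie algebra $\fg$, and with it a length function and balls:
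\[
\br(g):=\log\max\{\|\Ad(g)\|_{\mathrm{op}},\|\Ad(g^{-1})\|_{\mathrm{op}}\},\qquad G_{<r}:=\{g\in G\mid \br(g)<r\}.
\]
For a unitary representation $(\pi,\cH)$ and $v,w\in\cH$, put $\phi_{v,w}(g):=\langle\pi(g)v,w\rangle$.

Kazhdan and Yom Din proposed a substitute for Schur's relations that covers the whole tempered dual. They work over any local field. For real groups their statement is as follows.

\begin{conj}[{\cite[Conjecture 1.2]{KYD}}]\label{conj}
For every tempered, irreducible, unitary representation $(\pi,\cH)$ of $G$ there are $\mathbf d(\pi)\in\mathbb Z_{\ge0}$ and $\mathbf f(\pi)>0$ such that, for all $v_1,\dots,v_4\in\cH$, the quantity
\[
E_r(v_1,v_2,v_3,v_4):=\langle v_1,v_3\rangle\overline{\langle v_2,v_4\rangle}-\frac{\mathbf f(\pi)}{r^{\mathbf d(\pi)}}\int_{G_{<r}}\phi_{v_1,v_2}\overline{\phi_{v_3,v_4}}\,dg
\]
tends to $0$ as $r\to\infty$.
\end{conj}

\begin{thm}[Aubert--La Rosa \cite{ALR}]\label{ALR}
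Conjecture \ref{conj} holds for $K$-finite vectors.
\end{thm}

The non-Archimedean counterpart of Theorem \ref{ALR} is in \cite{KYD}. That paper also treats all vectors for $\mathrm{SL}_2(\mathbb R)$, and for the representation induced from the trivial character of a minimal parabolic subgroup (see also \cite{BBP}). These statements do not say how large $r$ must be for given vectors. Our aim is to find the size of $E_r$, uniformly in the radius and in the vectors.

The answer involves two measures of the size of a $K$-type. Let $\fg_j$ be the simple ideals of $\fg$ and $G_j$ the corresponding analytic subgroups. The pull-back of $\pi$ to $\prod_jG_j$ is a tensor product of irreducible representations $\pi_j$. Let $\fg'$ be the sum of the $\fg_j$ for which $\pi_j$ is \emph{not} square-integrable. For $\gamma\in\widehat K$, let $|\gamma|^2$ be the scalar by which $-\sum Y_i^2$ acts on $\gamma$, where $(Y_i)$ is an orthonormal basis of $\fk$. Put
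\[
\ell(\gamma):=\log(e+|\gamma|),
\]
and define $\ell'(\gamma)\le\ell(\gamma)$ in the same way with $\fk\cap\fg'$ in place of $\fk$. Writing $v_\gamma$ for the $\gamma$-isotypic component of $v$, we set
\[
\mathsf w_r(\gamma):=\begin{cases}\ell'(\gamma)/r&\text{if }\ell(\gamma)\le r,\\ 1&\text{if }\ell(\gamma)>r,\end{cases}
\qquad
\varepsilon_r(v,w):=\sum_{\gamma\in\widehat K}\mathsf w_r(\gamma)\bigl(\|v_\gamma\|^2+\|w_\gamma\|^2\bigr).
\]

\begin{thm}\label{Main}
Let $(\pi,\cH)$ be a tempered, irreducible, unitary representation of $G$. There is $C\ge1$ such that the following hold for all $r\ge1$ and all unit vectors in $\cH$:
\begin{enumerate}
\item[(1)] $\;|E_r(v_1,v_2,v_3,v_4)|\le C\,\varepsilon_{r/C}(v_1,v_2)^{1/2}\,\varepsilon_{r/C}(v_3,v_4)^{1/2}$;
\item[(2)] $\;E_r(v,w,v,w)\ge C^{-1}\varepsilon_{Cr}(v,w)-C/r$.
\end{enumerate}
\end{thm}

For example, let $G$ be simple and $\pi$ not square-integrable. Then $\mathsf w_r=\min\{1,\ell/r\}$, and the rescalings of $r$ are immaterial. If $v,w$ are unit vectors of types $\gamma,\delta$, we get
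\[
1-\frac{\mathbf f(\pi)}{r^{\mathbf d(\pi)}}\int_{G_{<r}}|\phi_{v,w}|^2\,dg\;\asymp\;\min\Bigl\{1,\frac{\log(|\gamma|+|\delta|)}{r}\Bigr\}
\]
as soon as $r$ and $|\gamma|+|\delta|$ exceed a constant.

By dominated convergence $\varepsilon_r(v,w)\to0$, so part (1) contains Theorem \ref{ALR} and Conjecture \ref{conj} for real groups. Together with part (2), it identifies the vectors that converge at a prescribed speed.

\begin{cor}\label{rates}
Let $v,w\in\cH$ be unit vectors and put $x_\gamma:=\|v_\gamma\|^2+\|w_\gamma\|^2$.
\begin{enumerate}
\item[(1)] For $0<a<1$, we have $E_r(v,w,v,w)=O(r^{-a})$ if and only if $\sum_{\ell(\gamma)>r}x_\gamma=O(r^{-a})$.
\item[(2)] If $\fg'=\fg$, then $E_r(v,w,v,w)=O(1/r)$ if and only if $\sum_\gamma\ell(\gamma)x_\gamma<\infty$.
\item[(3)] If $G$ is not compact, there are vectors for which $E_r$ tends to $0$ more slowly than any prescribed function tending to $0$.
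\end{enumerate}
\end{cor}

Along the way we find all the lower-order terms, and the leading constant. Realise $\pi$, with multiplicity $\mathbf m(\pi)$, in $\Ind_P^G(\sigma\otimes e^{i\nu_0})$, where $P=M_PA_PN_P$ and $\sigma$ is in the discrete series of $M_P$. Let $W_\pi$ be the stabiliser of $(\sigma,\nu_0)$ in the Weyl group of $\fa_P$. The first non-zero term of the Taylor series of the Plancherel density at $\nu_0$ is the square of a real homogeneous polynomial $\varpi$. Let $\partial(\varpi)$ be the corresponding differential operator, and let $B_P\subset\fa_P$ be the polytope on which all roots are at most $1$. The measures are specified in Section \ref{sec:2}.

\begin{thm}\label{Expansion}
We have
\begin{equation}\label{df}
\mathbf d(\pi)=\dim\fa_P+2\deg\varpi,\qquad
\mathbf f(\pi)=\frac{\mathbf m(\pi)}{|W_\pi|}\cdot\frac{(\partial(\varpi)\varpi)^2}{\int_{B_P}\varpi(H)^2\,dH}.
\end{equation}
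Moreover, there are a finite set $\mathcal F\subset\mathbb R$ and $\eta>0$, depending only on $\pi$, such that for all smooth vectors $v_1,\dots,v_4$ there are numbers $a_{j,\omega}$ with
\[
E_r(v_1,v_2,v_3,v_4)=\sum_{j=1}^{\mathbf d(\pi)}\sum_{\omega\in\mathcal F}a_{j,\omega}\,r^{-j}e^{i\omega r}+O(e^{-\eta r})\qquad(r\ge1).
\]
\end{thm}

\begin{rem}
The term $-C/r$ in Theorem \ref{Main} cannot be dropped. For $\mathrm{SL}_2(\mathbb C)$, the spherical function $t/\sinh t$ is integrated against $\sinh^2t\,dt$, so its $E_r$ vanishes identically. Our constants depend on $\pi$, and we make no claim about non-Archimedean groups.
\end{rem}

Kazhdan and Yom Din \cite[\S1.7]{KYD} suggested working out the relation between $\mathbf f(\pi)$ and the Plancherel density. They point to Ankabout \cite{An}, who treats $K$-finite vectors and regular infinitesimal characters. Formula \eqref{df} also covers the singular parameters and the reducible induced representations. For fixed $K$-types and a different truncation, inner product formulas with exponentially small error are due to Arthur \cite{Ar} and Delorme \cite{De}. Two recent papers contain thresholds of the same kind as ours. Over non-Archimedean fields, Aizenbud, Gourevitch, Kazhdan and Sayag \cite{AGKS} show that averages of matrix coefficients over balls satisfy a recurrence once the radius exceeds a multiple of the level. For real groups, Gimperlein and Kr\"otz \cite{GK} bound suprema of matrix coefficients from below, with a polynomial loss on balls of radius about $\log|\gamma|$. For Theorem \ref{Main} no such loss can be afforded.

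The proof has three steps. First, we bound $\int_{G_{<r}}|\phi_{v,w}|^2$ by $(r+C)^{\mathbf d(\pi)}/\mathbf f(\pi)$ for all unit vectors, using the Plancherel formula and Euclidean Fourier analysis. This method underlies the restriction estimate of Kaizuka \cite{Ka} for the spherical principal series. Here it has to produce the best constant, and the Maass--Selberg relations show that it does.

Secondly, the differential equations for matrix coefficients, used as in \cite{CM} and \cite[Chapter 4]{Wa}, give an expansion whose coefficients and remainder are polynomially bounded in $|\gamma|$. The remainder is negligible at a radius of order $\log|\gamma|$. Comparing with the first step at that radius improves the bounds on the coefficients to powers of $\log|\gamma|$.

Thirdly, we show that the first step loses a definite amount when the $K$-type is large. Near a face of its support, the horospherical Radon transform is a smoothing operator, so a boundary layer of width about $\log|\gamma|$ carries almost no mass. The smoothing comes from iterated convolution of singular measures, an idea taken from Ricci and Stein \cite{RS}.

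\medskip
\textbf{Section \ref{sec:2}:} We fix the notation and state the results of Harish-Chandra on which we rely. Theorem \ref{ALR} is not used.

\medskip
\textbf{Section \ref{sec:3}:} We carry out the first two steps and obtain Theorem \ref{Expansion}.

\medskip
\textbf{Section \ref{sec:4}:} We carry out the third step and prove Theorem \ref{Main} and Corollary \ref{rates}.

\section{Recollections on Harmonic Analysis}\label{sec:2}

From now on $(\pi,\cH)$ is tempered, irreducible and unitary. The letters $C,c,\epsilon$ denote positive constants that may change from line to line. They never depend on the radius, the $K$-types or the vectors. Unless marked otherwise, norms of operators are Hilbert--Schmidt norms.

\subsection{Parabolic subgroups and measures}

Fix a minimal parabolic subgroup $P_0=M_0A_0N_0$ with $\fa_0\perp\fk$. Let $\Sigma$ be the set of restricted roots, $\alpha_1,\dots,\alpha_n$ the simple roots, $\fa_0^+$ the open chamber and $\rho$ the half-sum of the positive roots with multiplicities. Subspaces of $\fa_0$ are identified with their duals and carry their Euclidean measures. Put
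\[
B:=\{H\in\fa_0\mid\beta(H)\le1\text{ for all }\beta\in\Sigma\}.
\]
The function $\br$ is subadditive and invariant under inversion, and $\br(k_1\exp(H)k_2)=\max_{\beta}\beta(H)$. If $\fg_j$ is not compact, $\theta_j$ denotes its highest restricted root. On $\fa_0^+$ we have $\max_\beta\beta=\max_j\theta_j$.

For a parabolic subgroup $Q=M_QA_QN_Q$ containing $A_0$, define $H_Q(g)\in\fa_Q$ by $g\in N_QM_Q\exp(H_Q(g))K$. The symbols $\fa_Q^+$ and $\rho_Q$ have their usual meaning, and $B_Q:=B\cap\fa_Q$.

\begin{lem}\label{proj}
We have $H_Q(g)\in\br(g)B_Q$ for all $g\in G$.
\end{lem}
\begin{proof}
We may assume $g\in Q$. Then $\Ad(g)$ is block triangular with respect to the weight spaces of $\fa_Q$. Since $M_Q$ has no non-trivial positive character, the block of weight $\beta$ has an eigenvalue of modulus at least $e^{\beta(H_Q(g))}$.
\end{proof}

For standard $Q$, let $\fa_0^{Q,+}$ be the positive chamber of $M_Q$ in $\fa_0\cap\mathfrak m_Q$. Let $\Omega_Q$ be the product of the functions $(e^\beta-e^{-\beta})^{\dim\fg_\beta}$ over the positive roots of $M_Q$. We give $M_Q$ the Haar measure which in Cartan coordinates is $\Omega_Q(Y)\,dk_1\,dY\,dk_2$, with $Y\in\fa_0^{Q,+}$ and with probability measures on $K\cap M_Q$. For $Q=G$ this normalises $dg$. That is harmless, since $\mathbf f(\pi)$ and the Plancherel density both scale inversely to $dg$. If $H\to\infty$ in a closed subcone of $\fa_Q^+\cup\{0\}$, then, locally uniformly in $Y$,
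\begin{equation}\label{jac}
e^{-2\rho_Q(H)}\,\Omega_G(Y+H)\longrightarrow\Omega_Q(Y).
\end{equation}

\subsection{$K$-types}

Let $\tau=(\gamma,\delta)$ be a pair of $K$-types of $\pi$. Put
\[
\cT(\tau):=\mathrm{Hom}(\cH(\delta),\cH(\gamma))\subset\mathrm{End}(\cH),\qquad \ell(\tau):=\max\{\ell(\gamma),\ell(\delta)\},
\]
and define $\ell'(\tau)$ and $\mathsf w_r(\tau)$ by taking maxima in the same way. For $T\in\cT(\tau)$, set
\[
\phi_T(g):=\tr(\pi(g)T),\qquad \cM_T(r):=\int_{G_{<r}}|\phi_T|^2\,dg.
\]
The operator $T=\langle\cdot,w\rangle v$ gives $\phi_T=\phi_{v,w}$. Since the balls are $K$-bi-invariant, functions $\phi_T$ belonging to different $\tau$ are orthogonal on $G_{<r}$. Also $\cM_{T^*}=\cM_T$, which allows us to exchange $\gamma$ and $\delta$.

\begin{lem}\label{poly}
We have $\dim\cT(\tau)\le e^{C\ell(\tau)}$. Given $u_1,u_2\in U(\fg_{\mathbb C})$, there is $C$ such that
\[
e^{\rho(H)}|\phi_{u_1v,u_2w}(\exp H)|\le e^{C\ell(\tau)}(1+|H|)^C
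\]
for all unit vectors $v\in\cH(\gamma)$, $w\in\cH(\delta)$ and all $H\in\overline{\fa_0^+}$.
\end{lem}
\begin{proof}
Harish-Chandra's bound $\dim\cH(\gamma)\le(\dim\gamma)^2$ gives the first claim. It also bounds the dimension of the span of $\pi(K)u_1v$ polynomially in $|\gamma|$. The Casimir element acts by a scalar, so the sum of the squares of an orthonormal basis of $\fg$ acts on $\cH(\gamma)$ by a scalar $O(1+|\gamma|^2)$. By ellipticity, $\|u_1v\|$ is polynomially bounded too. By \cite{CHH}, $K$-finite vectors of a tempered representation satisfy
\[
|\phi_{v',w'}|\le(\dim\langle \pi(K)v'\rangle\dim\langle \pi(K)w'\rangle)^{1/2}\|v'\|\|w'\|\,\Xi.
\]
We conclude with the standard estimate $\Xi(\exp H)\le Ce^{-\rho(H)}(1+|H|)^C$.
\end{proof}

\subsection{The Plancherel density}

By \cite[Chapter 5]{Wa}, there are a standard parabolic subgroup $P$, a discrete series representation $\sigma$ of $M_P$ and $\nu_0\in\fa_P$ such that $\pi$ is a direct summand of $I_{\nu_0}$, where $I_\nu:=\Ind_P^G(\sigma\otimes e^{i\nu})$. In the compact picture all the $I_\nu$ act on one Hilbert space $\mathcal V$, and $I_\nu|_K$ does not depend on $\nu$. We write
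\[
F(\nu)=\int_{\fa_P}\check F(H)e^{i\langle\nu,H\rangle}\,dH,
\]
and normalise $d\nu$ so that $F\mapsto\check F$ is an isometry.

For standard $Q$, let $W(P,Q)$ be the set of isomorphisms $\fa_P\to\fa_Q$ induced by the Weyl group of $\fa_0$. The chambers $s^{-1}\fa_Q^+$, for all such $Q$ and $s\in W(P,Q)$, partition the regular set of $\fa_P$. Let $W_\sigma\subset W(P,P)$ be the stabiliser of $\sigma$, so that $W_\pi$ is the stabiliser of $\nu_0$ in $W_\sigma$.

\begin{thm}[Harish-Chandra]\label{Planch}
There is a $W_\sigma$-invariant function $\mu\ge0$ on $\fa_P$, the Plancherel density, with the following properties.
\begin{enumerate}
\item[(1)] We have $I_{w\nu}\cong I_\nu$ for $w\in W_\sigma$. For $h\in L^1(G)\cap L^2(G)$, the contribution of the series $(I_\nu)$ to $\|h\|_2^2$ is
\[
\frac1{|W_\sigma|}\int_{\fa_P}\|I_\nu(h)\|^2\mu(\nu)\,d\nu\le\|h\|_2^2.
\]
\item[(2)] Up to a positive constant, $\mu(\nu)=\prod_\alpha\mu_\alpha(\langle\alpha,\nu\rangle)$, where $\alpha$ runs over the reduced roots of $(P,A_P)$. Each $\mu_\alpha$ is real analytic on $\mathbb R$, positive away from $0$, and bounded below by a positive constant near $\pm\infty$.
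\item[(3)] The same holds for the Levi subgroup $L=M_QA_Q$ of any $Q\supset P$, the product being taken over the roots that occur in $L$.
\end{enumerate}
\end{thm}
\begin{proof}
These are the Plancherel theorem, the product formula and the explicit formula for the factors in \cite{HC3}. See also \cite[Chapter 13]{Wa}.
\end{proof}

By (2) we can write $\mu=q^2\mu_1$, where $q$ is a product of roots and $\mu_1\ge c$ is real analytic. Both $q^2$ and $\mu_1$ are $W_\sigma$-invariant, because the finite group $W_\sigma$ preserves the order of vanishing of $\mu$ along hyperplanes. Let $\varpi$ be the lowest-order term of $\nu\mapsto(q\sqrt{\mu_1})(\nu_0+\nu)$. It is a non-zero real multiple of a product of roots, and $\varpi\circ w=\mathrm{sgn}(w)\varpi$ for $w\in W_\pi$, with $\mathrm{sgn}(w)=\pm1$. Put $\kappa:=\partial(\varpi)\varpi>0$. If $F$ is continuous at $\nu_0$ and $\varpi(\nu-\nu_0)F(\nu)$ is smooth there, Taylor's formula gives
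\begin{equation}\label{taylor}
\partial(\varpi)\bigl[\varpi(\nu-\nu_0)F(\nu)\bigr]_{\nu=\nu_0}=\kappa F(\nu_0).
\end{equation}
We \emph{define} $d$ and $f$ to be the right-hand sides in \eqref{df}. Proposition \ref{limit} will show that they are $\mathbf d(\pi)$ and $\mathbf f(\pi)$.

\subsection{Constant terms}

Let $\mathcal S:=\mathrm{Hom}(\mathcal V(\delta),\mathcal V(\gamma))$ for two fixed $K$-types, and let $Q$ be standard with $W(P,Q)\neq\emptyset$.

\begin{thm}[Harish-Chandra]\label{CT}
There are a finite-dimensional space $\mathcal C$ of continuous, square-integrable functions on $K\times M_Q\times K$, and meromorphic functions $c_s(\nu)\in\mathrm{Hom}(\mathcal S,\mathcal C)$ for $s\in W(P,Q)$, such that the following hold for $S\in\mathcal S$.
\begin{enumerate}
\item[(1)] After multiplication by a product of roots, $c_s$ is holomorphic near $\fa_P$. In the variable $m\in M_Q$, the function $c_s(\nu)S$ is a sum of matrix coefficients of $s\sigma$.
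\item[(2)] For $H\in\fa_Q$, the sum $\Gamma(\nu,H):=\sum_se^{i\langle s\nu,H\rangle}c_s(\nu)S$ extends continuously to all $\nu\in\fa_P$. For each $\nu\in\fa_P$,
\[
e^{\rho_Q(H)}\tr\bigl(I_\nu(k_1m\exp(H)k_2)S\bigr)-\Gamma(\nu,H)(k_1,m,k_2)\longrightarrow0
\]
locally uniformly in $(k_1,m,k_2)$, as $H\to\infty$ in a closed subcone of $\fa_Q^+\cup\{0\}$.
\item[(3)] For regular $\nu\in\fa_P$ we have $\mu(\nu)\|c_s(\nu)S\|_2^2=\|S\|^2$.
\end{enumerate}
\end{thm}
\begin{proof}
Parts (1) and (2) are the theory of the constant term of Eisenstein integrals \cite{HC1,HC2}. For the dependence on $\nu$, see also \cite{Ca} and \cite[Chapter 12]{Wa}. Part (3) is the Maass--Selberg relation \cite{HC3}. The constants that appear there cancel against those of the Plancherel formula, because $\mu$ is the full density of Theorem \ref{Planch} and our measures satisfy \eqref{jac}.
\end{proof}

The functions $b=c_s(\nu)S$ satisfy $b(k_1\xi_1,m,\xi_2k_2)=b(k_1,\xi_1m\xi_2,k_2)$ for $\xi_1,\xi_2\in K\cap M_Q$. Hence $\|b\|_2^2$ is the integral of $|b(k_1,\exp Y,k_2)|^2\Omega_Q(Y)$ over $K\times\fa_0^{Q,+}\times K$. If $P=G$, then $b(k_1,m,k_2)=\tr(\pi(k_1mk_2)S)$ and (3) is Schur orthogonality.

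\section{Asymptotic behaviour of truncated integrals}\label{sec:3}

In this section and the next, $T$ is an element of $\cT(\tau)$ with $\|T\|=1$, and $\ell:=\ell(\tau)\ge1$.

\subsection{A uniform upper bound}

We start with a minorant of $\mu$ of exponential type that is exact at $\nu_0$.

\begin{lem}\label{minorant}
There is a function $\chi$ with $\check\chi\in C_c^\infty(\fa_P)$ and $\chi(\nu_0)=\sqrt{\mu_1(\nu_0)}$ such that $\Psi:=q\chi$ satisfies
\[
\sum_{w\in W_\sigma}|\Psi(w\nu)|^2\le|W_\pi|\,\mu(\nu)\qquad(\nu\in\fa_P).
\]
\end{lem}
\begin{proof}
Choose a real polynomial $p$ that has the same value and gradient as $\sqrt{\mu_1}$ at $\nu_0$ and vanishes at the other points of $W_\sigma\nu_0$. Let $\check\psi$ be an even, smooth, compactly supported probability density. Then $\psi$ is rapidly decreasing and $|\psi(\nu)|^2\le1-c\min\{1,|\nu|^2\}$. Put $\chi(\nu):=p(\nu)\psi(R(\nu-\nu_0))$. We must show that, for large $R$, the $W_\sigma$-invariant function $F(\nu):=\sum_w|\chi(w\nu)|^2/\mu_1(\nu)$ is at most $|W_\pi|$.

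For $x:=|\nu-\nu_0|\le1$ we have
\[
F(\nu)\le|W_\pi|\bigl(1-c\min\{1,R^2x^2\}\bigr)+Cx^2,
\]
with $C$ independent of $R$. Fix $x_0\in(0,1]$ with $Cx_0^2\le c$. If $cR^2\ge C$, then $F\le|W_\pi|$ within distance $x_0$ of $W_\sigma\nu_0$. On the rest of $\fa_P$, $F$ tends to $0$ uniformly as $R\to\infty$.
\end{proof}

Fix $C_1$ such that $\check\Psi$ is supported in $C_1B_P$.

\begin{prop}\label{upper}
For all $r>0$ we have $f\,\cM_T(r)\le(r+C_1)^d$.
\end{prop}
\begin{proof}
Put $h:=\mathbf 1_{G_{<r}}\overline{\phi_T}$ and $\Phi(\nu):=\Psi(\nu)I_\nu(h)$. As $h$ is $K$-finite on both sides, $\Phi$ takes values in a finite-dimensional space. In the compact picture, $I_\nu(g)$ depends on $\nu$ only through the factors $e^{i\langle\nu,H_P(kg)\rangle}$, $k\in K$. By Lemma \ref{proj}, $\check\Phi$ is therefore supported in $(r+C_1)B_P$. Averaging over $W_\sigma$, and using Lemma \ref{minorant} and Theorem \ref{Planch}(1), we get
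\begin{equation}\label{L2}
\|\check\Phi\|_2^2=\int|\Psi(\nu)|^2\|I_\nu(h)\|^2\,d\nu\le|W_\pi|\,\|h\|_2^2=|W_\pi|\,\cM_T(r).
\end{equation}
By \eqref{taylor}, $(\partial(\varpi)\Phi)(\nu_0)=\kappa I_{\nu_0}(h)$. Moreover
\[
\cM_T(r)=\tr(\pi(h)T)\le\|\pi(h)\|\le\mathbf m(\pi)^{-1/2}\|I_{\nu_0}(h)\|.
\]
Consequently
\begin{equation}\label{L1}
\cM_T(r)\le\frac{1}{\kappa\sqrt{\mathbf m(\pi)}}\int_{(r+C_1)B_P}|\varpi(H)|\,\|\check\Phi(H)\|\,dH.
\end{equation}
The Cauchy--Schwarz inequality, \eqref{L2} and the homogeneity of $\varpi$ now give $\cM_T(r)^2\le f^{-1}(r+C_1)^d\cM_T(r)$.
\end{proof}

\subsection{The leading term}

\begin{prop}\label{limit}
We have $\lim_{r\to\infty}r^{-d}\cM_T(r)=1/f$.
\end{prop}
\begin{proof}
By Proposition \ref{upper}, it suffices to bound the lower limit from below. Let $S\in\mathcal S$ be $\mathbf m(\pi)^{-1}T\otimes1$ on the $\pi$-isotypic component $\cH\otimes\mathbb C^{\mathbf m(\pi)}$ of $I_{\nu_0}$, and $0$ on its orthogonal complement. Then $\tr(I_{\nu_0}(g)S)=\phi_T(g)$ and $\|S\|^2=1/\mathbf m(\pi)$. Also, $S$ commutes with every self-intertwining operator of $I_{\nu_0}$.

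By Theorem \ref{CT}(3), the function $\tilde c_s(\nu):=\varpi(\nu-\nu_0)c_s(\nu)$ is bounded on the regular real points near $\nu_0$. Its possible poles lie on real hyperplanes, so it is holomorphic at $\nu_0$. Put $b_s:=\tilde c_s(\nu_0)S$. Then $\|b_s\|_2=\|S\|$. We claim that
\begin{equation}\label{sign}
b_{sw}=\mathrm{sgn}(w)\,b_s\qquad(w\in W_\pi).
\end{equation}
Let $U_\nu$ be a unitary operator intertwining $I_\nu$ with $I_{w\nu}$. Then $\tr(I_\nu(g)S)=\tr(I_{w\nu}(g)U_\nu SU_\nu^{-1})$. For generic $\nu$ the exponents $s\nu$ are distinct, and comparing constant terms gives
\[
\tilde c_{sw}(\nu)S=\mathrm{sgn}(w)\,\tilde c_s(w\nu)(U_\nu SU_\nu^{-1}).
\]
Each $U_\nu$ preserves the $K$-isotypic subspaces, which are finite-dimensional. So, along a sequence of generic $\nu\to\nu_0$, the $U_\nu$ converge strongly to a unitary self-intertwining operator of $I_{\nu_0}$. This operator commutes with $S$, and \eqref{sign} follows.

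Applying \eqref{taylor} to $\Gamma(\cdot,H)$, we obtain
\[
\kappa\,\Gamma(\nu_0,H)=i^{\deg\varpi}\sum_{s\in W(P,Q)}\varpi(s^{-1}H)e^{i\langle s\nu_0,H\rangle}b_s+O\bigl((1+|H|)^{\deg\varpi-1}\bigr),
\]
with no error term if $\varpi$ is constant. For each $Q$ choose compact sets $Y_Q\subset\fa_0^{Q,+}$ and $Z_Q\subset\fa_Q^+\cap\operatorname{int}B$. For large $r$ the sets $Y_Q+rZ_Q$ are disjoint and lie in $\fa_0^+\cap\operatorname{int}(rB)$. We integrate $|\phi_T|^2$ over the corresponding parts of $G_{<r}$, using Theorem \ref{CT}(2) and \eqref{jac}. After rescaling $H$ by $r$, the cross terms with $s\nu_0\ne s'\nu_0$ vanish in the limit by the Riemann--Lebesgue lemma. Letting $Y_Q$ and $Z_Q$ increase, we find
\[
\liminf_{r\to\infty}\frac{\cM_T(r)}{r^d}\ge\frac1{\kappa^2}\sum_Q\int_{\fa_Q^+\cap B}\sum_{\lambda\in\fa_Q}\Bigl\|\sum_{s:\,s\nu_0=\lambda}\varpi(s^{-1}H)b_s\Bigr\|_2^2\,dH.
\]
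By \eqref{sign}, $\varpi(s^{-1}H)b_s$ depends only on the coset $sW_\pi$. If $s\nu_0=s'\nu_0$ and $sW_\pi\ne s'W_\pi$, then $s\sigma\not\cong s'\sigma$, and $b_s\perp b_{s'}$ by Schur orthogonality on $M_Q$. The right-hand side is therefore
\[
\frac{|W_\pi|}{\kappa^2\mathbf m(\pi)}\sum_{Q,s}\int_{\fa_Q^+\cap B}\varpi(s^{-1}H)^2\,dH=\frac{|W_\pi|}{\kappa^2\mathbf m(\pi)}\int_{B_P}\varpi(H)^2\,dH=\frac1f.\qedhere
\]
\end{proof}

\subsection{The lower-order terms}

Let $H_1,\dots,H_n$ be the basis of $\fa_0$ dual to the simple roots. For $t\in[0,\infty)^n$ put $H_t:=\sum t_iH_i$, $z_i:=e^{-t_i}$, $\partial_i:=\partial/\partial t_i$ and
\[
u_T(t):=\Omega_G(H_t)\int_{K\times K}|\phi_T(k_1\exp(H_t)k_2)|^2\,dk_1\,dk_2.
\]

\begin{lem}\label{ODE}
There is a non-constant monic polynomial $p$, depending only on $\pi$, with the following property. For every $J\subset\{1,\dots,n\}$ and every differential operator $D$ with constant coefficients, there is $C$ such that
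\[
\Bigl|D\prod_{i\in J}p(\partial_i)\,u_T(t)\Bigr|\le e^{C\ell}(1+|t|)^C\prod_{i\in J}z_i.
\]
\end{lem}
\begin{proof}
For $K$-finite $v,w$ put $F_{v,w}(t):=e^{\rho(H_t)}\phi_{v,w}(\exp H_t)$. Then
\begin{equation}\label{rules}
(\partial_i-\rho(H_i))F_{v,w}=F_{H_iv,w},\qquad F_{Xv,w}=-e^{-\beta(H_t)}F_{v,Xw}\quad(X\in\fg_{-\beta}).
\end{equation}
Let $\mathcal N$ be the $\mathbb C[z_1,\dots,z_n]$-module generated by the functions $(v,w,t)\mapsto F_{u_1v,u_2w}(t)$, with $u_1,u_2\in U(\fg_{\mathbb C})$. Both $\mathcal N$ and $z_i\mathcal N$ are stable under differentiation.

Let $\mathfrak l_i$ be the centraliser of $H_i$, and let $\bar{\mathfrak n}_i$ be the sum of the $\fg_{-\beta}$ with $\beta(H_i)>0$. Reduction modulo $\bar{\mathfrak n}_iU(\fg_{\mathbb C})$ defines the Harish-Chandra homomorphism $Z(\fg_{\mathbb C})\to Z(\mathfrak l_{i,\mathbb C})$, and the target is finite over the image. As $H_i\in Z(\mathfrak l_{i,\mathbb C})$, some monic polynomial in $H_i$ with coefficients in $Z(\fg_{\mathbb C})$ lies in $\bar{\mathfrak n}_iU(\fg_{\mathbb C})$. Since $Z(\fg_{\mathbb C})$ acts on $\pi$ by scalars, \eqref{rules} shows that a non-zero polynomial in $\partial_i$ annihilates $\mathcal N/z_i\mathcal N$.

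Let $\mathcal N_2$ be the span of the products $N(v,w,t)\overline{N'(v',w',t)}$ with $N,N'\in\mathcal N$. Then $\mathcal N_2/z_i\mathcal N_2$ is a quotient of the tensor product of $\mathcal N/z_i\mathcal N$ with its conjugate, on which $\partial_i$ acts by the Leibniz rule. So there is $p$ with $p(\partial_i)\mathcal N_2\subset z_i\mathcal N_2$ for every $i$. As $\partial_i$ commutes with $z_j$ for $j\ne i$, the operator $D\prod_{i\in J}p(\partial_i)$ maps $\mathcal N_2$ into $(\prod_{i\in J}z_i)\mathcal N_2$.

Finally, $e^{-2\rho(H_t)}\Omega_G(H_t)$ is a polynomial in the $z_i$. Expand $\pi(k_2)T\pi(k_1)$ in orthonormal bases. This exhibits $u_T$ as a combination of at most $(\dim\cT(\tau))^2$ values of one fixed element of $\mathcal N_2$ at unit vectors of types $\gamma,\delta$, with coefficients of modulus at most $1$. Lemma \ref{poly} completes the proof.
\end{proof}

\begin{prop}\label{expand}
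There are a finite set $\mathcal F\subset\mathbb R$ and $\eta>0$, depending only on $\pi$, such that for $r\geq 1$
\[
\Bigl|f\cM_T(r)-r^d-\sum_{j=1}^d\sum_{\omega\in\mathcal F}a_{j,\omega}(T)\,r^{d-j}e^{i\omega r}\Bigr|\le e^{C\ell-\eta r},\qquad|a_{j,\omega}(T)|\le C\ell^j.
\]
In particular,
\begin{equation}\label{first}
|f\cM_T(r)-r^d|\le C\ell\,r^{d-1}\qquad(r\ge1).
\end{equation}
\end{prop}
\begin{proof}
By an \emph{expansion space} we mean the space of measurable functions
\[
y(t)=\sum b_{j,\omega}t^je^{i\omega t}+y_*(t)
\]
on $(0,\infty)$ with finite norm $\sum|b_{j,\omega}|+\sup_te^{\eta t}|y_*(t)|$, for a fixed finite set of pairs $(j,\omega)\in\mathbb Z_{\ge0}\times\mathbb R$ and a fixed $\eta>0$. Dilation, multiplication and the convolution $\int_0^ty(t-s)y'(s)\,ds$ are bounded operations from expansion spaces into another expansion space. To see this for the convolution of an exponential polynomial with a remainder, write $\int_0^t=\int_0^\infty-\int_t^\infty$.

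Let $\mathsf g$ be the following fundamental solution of $p(d/dx)$. For $x>0$, it is the sum of the residues of $e^{\zeta x}/p(\zeta)$ at the roots with $\operatorname{Re}\zeta\le0$. For $x<0$, it is minus the sum of the other residues. If $u$ and its derivatives have polynomial growth on $[0,\infty)$, integration by parts gives
\[
u(t)=\sum_{k<\deg p}u^{(k)}(0)\,y_k(t)+\int_0^\infty\bigl(p(d/ds)u\bigr)(s)\,\mathsf g(t-s)\,ds\qquad(t>0),
\]
where the $y_k$ are fixed combinations of derivatives of $\mathsf g$. The functions $y_k$ and $\mathsf g(\cdot-s)$ lie in one expansion space with $\eta<1/2$, and $\mathsf g(\cdot-s)$ has norm $O(e^{s/2})$.

Apply this formula to $u_T$ in each variable, and use Lemma \ref{ODE}. We see that $u_T$ is a finite sum of integrals of products $\prod_iy^{(i)}(t_i)$, with all the $y^{(i)}$ in the unit ball of that space, against measures of total variation at most $e^{C\ell}$.

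Up to a constant, $\cM_T(r)$ is the integral of $u_T$ over the set where $\theta_j(H_t)<r$ for all $j$. Here $\theta_j=\sum n_i\alpha_i$, the sum being over the simple roots of $\fg_j$, and every $n_i$ is positive. So the integral of $\prod_iy^{(i)}(t_i)$ is a product over $j$. The $j$-th factor is the convolution of the constant function $1$ with the functions $n_i^{-1}y^{(i)}(\cdot/n_i)$, evaluated at $r$. Hence $\cM_T$ has norm at most $e^{C\ell}$ in an expansion space that depends only on $\pi$. We may thus write
\[
f\cM_T(r)-r^d=y(r)+O(e^{C\ell-\eta r}),\qquad y(r)=\sum b_{j,\omega}r^je^{i\omega r}.
\]

It remains to bound the coefficients. As $R\to\infty$, the Gram matrix of the functions $x^je^{i\omega Rx}$ in $L^2([1,2])$ converges to a positive definite matrix. Hence, for all $R$ larger than a constant,
\[
|b_{j,\omega}|R^j\le C\sup_{[R,2R]}|y|.
\]
Letting $R\to\infty$ and using Proposition \ref{limit}, we see that $b_{j,\omega}=0$ for $j\ge d$. Now take $R=C_0\ell$, with $C_0$ so large that the remainder is at most $e^{-\eta r/2}$ for $r\ge R$. Proposition \ref{upper} bounds the supremum by $CR^d$, so $|b_{j,\omega}|\le C\ell^{d-j}$. This proves the expansion, and it proves \eqref{first} for $r\ge C_0\ell$. For $r\le C_0\ell$, \eqref{first} follows from Proposition \ref{upper}.
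\end{proof}

Define a positive operator $\mathsf A_{r,\tau}$ on $\cT(\tau)$ by
\[
\langle\mathsf A_{r,\tau}T_1,T_2\rangle=fr^{-d}\int_{G_{<r}}\phi_{T_1}\overline{\phi_{T_2}}\,dg.
\]
By Proposition \ref{limit} and polarisation, $\mathsf A_{r,\tau}\to1$ as $r\to\infty$. Thus $\mathbf d(\pi)=d$ and $\mathbf f(\pi)=f$. For arbitrary $v,w\in\cH$, the series $\sum\phi_{v_\gamma,w_\delta}$ converges to $\phi_{v,w}$ uniformly, when summed over increasing product sets. Hence
\begin{equation}\label{blocks}
E_r(v_1,v_2,v_3,v_4)=\sum_\tau\bigl\langle(1-\mathsf A_{r,\tau})T_\tau,T'_\tau\bigr\rangle,
\end{equation}
where $T_\tau:=\langle\cdot,(v_2)_\delta\rangle(v_1)_\gamma$ and $T'_\tau:=\langle\cdot,(v_4)_\delta\rangle(v_3)_\gamma$.

\begin{proof}[Proof of Theorem \ref{Expansion}]
We have just proved \eqref{df}. Polarise Proposition \ref{expand} and insert it in \eqref{blocks}. The coefficients and the remainders can be summed over $\tau$, because a smooth vector $v$ satisfies $\sum_\gamma e^{C\ell(\gamma)}\|v_\gamma\|^2<\infty$ for every $C$.
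\end{proof}

\section{Quantitative Orthogonality}\label{sec:4}

\subsection{A smoothing property of the Radon transform}

Define $|\gamma|_j$ like $|\gamma|$, using $\fk\cap\fg_j$, so that $|\gamma|^2=\sum_j|\gamma|_j^2$. If $\fg_j$ is compact, $|\gamma|_j$ is the same for all $K$-types of $\pi$. Suppose that $G$ is not compact. After replacing $T$ by $T^*$ if necessary, we can choose a non-compact $\fg_j$ such that
\begin{equation}\label{bigj}
1+|\gamma|_j\ge c\,e^{\ell}.
\end{equation}
For each non-compact $\fg_j$, fix a non-zero $X\in\fg_{\theta_j}$ and a probability density $\varrho\in C_c^\infty(\mathbb R)$ such that $\br(\exp tX)<1$ on its support.

\begin{lem}\label{smoothing}
Let $R$ be a unitary representation of $G$, and let $\xi$ be a unit vector of $K$-type $\gamma$. Then
\[
\int_K\Bigl\|\int_{\mathbb R}\varrho(t)R(\exp(tX)k)\xi\,dt\Bigr\|^2dk\le C(1+|\gamma|_j)^{-\epsilon}.
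\]
\end{lem}
\begin{proof}
We may assume that $\xi$ is smooth and that $N:=|\gamma|_j\ge1$. The left-hand side is $\langle S\xi,\xi\rangle$, where $S$ is the positive operator
\[
S:=\int_K\int_{\mathbb R}\varrho_2(t)R\bigl(\exp(t\Ad(k^{-1})X)\bigr)\,dt\,dk,\qquad\varrho_2:=\varrho*\varrho(-\,\cdot).
\]
Put $m:=\dim\fg_j$. By Jensen's inequality $\langle S\xi,\xi\rangle^m\le\|S^m\xi\|$, so it suffices to bound $\|S^m\xi\|$. We have $S^m=\int a(z)R(\Theta(z))\,dz$. Here $z=(k_i,t_i)_i$ runs over $(K\times\mathbb R)^m$, the function $a$ is smooth with compact support, and
\[
\Theta(z):=\prod_{i=1}^m\exp(t_i\Ad(k_i^{-1})X)\in G_j.
\]
Let $J(z)$ be the Jacobian of $\Theta$ in the variables $t_i$, with respect to a left-invariant frame. As $N_0$ fixes $X$ and $A_0$ rescales it, $\Ad(K)X$ has the same span as $\Ad(G)X$, namely $\fg_j$. So $J\neq0$ at some point with $t=0$. Since $J$ is analytic and $K$ is connected, $|J|^{-\epsilon}$ is integrable on the support of $a$ for some $\epsilon>0$.

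Let $(Y_i)$ be an orthonormal basis of $\fk\cap\fg_j$. Then $\xi=\sum_iY_i\xi_i$, where $\xi_i:=-N^{-2}Y_i\xi$ has norm at most $N^{-1}$. By Cramer's rule there are smooth vector fields $V_i$ with $d\Theta(V_i)=JY_i$. Thus
\[
J(z)\,R(\Theta(z))Y_i\xi_i=V_i\bigl[R(\Theta(z))\xi_i\bigr].
\]
For $0<b\le1$, use a smooth function of $J/b$ to split the integral for $S^m\xi$ into a part where $|J|\le2b$ and a part where $|J|\ge b$. The first part is $O(b^\epsilon)$. The second is $O(b^{-2}N^{-1})$, after one integration by parts. Take $b=N^{-1/3}$.
\end{proof}

Let $Q$ be a standard parabolic subgroup and $L:=M_QA_Q$. For a bounded function $h$ that vanishes outside $G_{<r}$, put
\[
\cR_Qh(k_1,x,k_2):=e^{\rho_Q(H_Q(x))}\int_{N_Q}h(k_1^{-1}xuk_2)\,du\qquad(k_1,k_2\in K,\ x\in L).
\]
With a suitable normalisation of $du$, the following holds for every Hilbert representation $\lambda$ of $L$ that is unitary on $K\cap L$. In the compact picture, $\Ind_Q^G(\lambda)(h)$ is the integral operator on $K$ with kernel
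\begin{equation}\label{kernel}
(k_1,k_2)\longmapsto\int_L\cR_Qh(k_1,x,k_2)\lambda(x)\,dx.
\end{equation}

\begin{lem}\label{radon}
Let $D\subset L$ be measurable. Suppose that $\{u\in N_Q\mid\br(xu)<r+1\}$ has measure at most $V$ for every $x\in D$. Then
\[
\int_{K\times D\times K}|\cR_Qh|^2\le CV\|h\|_2^2.
\]
If $\fg_{\theta_j}\subset\mathfrak n_Q$, and $h$ has type $\gamma$ or $\bar\gamma$ under right translation, then the right-hand side may be multiplied by $(1+|\gamma|_j)^{-\epsilon}$.
\end{lem}
\begin{proof}
For the first claim put $h_k(g):=h(gk)$. For the second put $h_k(g):=\int\varrho(t)h(g\exp(tX)k)\,dt$. In both cases $h_k$ vanishes outside $G_{<r+1}$, and
\[
\int_{N_Q}h(k_1^{-1}xuk_2)\,du=\int_{N_Q}h_{k_2}(k_1^{-1}xu)\,du.
\]
Apply the Cauchy--Schwarz inequality in $u$. In the coordinates $g=k_1^{-1}xu$, the measure $dg$ is proportional to $e^{2\rho_Q(H_Q(x))}\,dk_1\,dx\,du$. This gives the bound $CV\int_K\|h_k\|_2^2\,dk$. For the second claim, apply Lemma \ref{smoothing} to the right regular representation.
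\end{proof}

\subsection{Large $K$-types}

The first consequence is that balls of radius much smaller than $\ell$ carry almost no mass.

\begin{prop}\label{small}
For $r\ge1$ we have $\cM_T(r)\le e^{Cr-\epsilon\ell}$.
\end{prop}
\begin{proof}
We may assume that $G$ is not compact and that \eqref{bigj} holds. Put $h:=\mathbf 1_{G_{<r}}\overline{\phi_T}$ and $h^*(g):=\overline{h(g^{-1})}$. By Casselman's subrepresentation theorem \cite{CM}, the $(\fg,K)$-module of $\pi$ embeds in $I:=\Ind_{P_0}^G(\lambda)$ for some finite-dimensional $\lambda$. The $K$-finite matrix coefficients depend only on the module, so $I(h)$ and $I(h^*)$ act on this submodule as $\pi(h)$ and $\pi(h^*)$. The trace of an operator on an invariant subspace is bounded by its trace norm. Therefore
\[
\|h\|_2^4\le\|\pi(h)\|^2=\tr\bigl(\pi(h^*)\pi(h)\bigr)\le\|I(h^*)\|\,\|I(h)\|.
\]

Let $x\in M_0A_0$ and $u\in N_0$ satisfy $\br(xu)<r+1$. Lemma \ref{proj} gives $\br(x)<r+1$, and hence $\br(u)<2r+2$. Since $\operatorname{ad}(\log u)$ is a polynomial in $\Ad(u)$, Lemma \ref{radon} applies with $D=M_0A_0$ and $V=e^{Cr}$. The relevant $x$ form a set of measure at most $e^{Cr}$, on which $\|\lambda(x)\|\le e^{Cr}$. So \eqref{kernel} gives
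\[
\|I(h^*)\|\le e^{Cr}\|h\|_2,\qquad\|I(h)\|\le e^{Cr-\epsilon\ell}\|h\|_2.
\]
As $\|h\|_2^2=\cM_T(r)$, the result follows.
\end{proof}

The next proposition shows that this missing mass is not recovered at larger radii.

\begin{prop}\label{edge}
Suppose that $\fg'=\fg\ne0$. Then, for $r\ge1$,
\[
f\cM_T(r)\le r^d-c\min\{r,\ell\}\,r^{d-1}+Cr^{d-1}.
\]
\end{prop}
\begin{proof}
We may assume \eqref{bigj}. Put $\theta:=\theta_j$. If $\fg_j$ did not meet $\fa_P$, it would lie in $\mathfrak m_P$ and $\pi_j$ would be square-integrable. So $d\ge1$, and the orthogonal projection $\theta_P$ of $\theta$ to $\fa_P$ is non-zero. It is dominant, being the projection of a dominant vector to the span of a face of the chamber. Let $Q\supset P$ be the standard parabolic subgroup whose Levi subgroup $L$ is the centraliser of $\theta_P$. Then $\theta_P\in\fa_Q^+$. Also $\fg_\theta\subset\mathfrak n_Q$, because $\langle\theta,\theta_P\rangle>0$.

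Let $h$ and $\Phi$ be as in the proof of Proposition \ref{upper}. Put $r_1:=r+C_1$, let $0<s\le\min\{r,\ell\}$, and consider the layer
\[
Z:=\{H\in r_1B_P\mid\theta(H)>r_1-s\}.
\]
It lies in the shell $r_1B_P\setminus(r_1-s)B_P$. It contains the part of this shell in the cone $\{H\in\fa_P\mid\theta(H)=\max_\beta\beta(H)\}$. This cone has interior points, since it contains every $H\in\fa_P^+$ whose components outside $\fg_j$ are small enough. By homogeneity,
\begin{equation}\label{layer}
c\,s\,r^{d-1}\le\int_Z\varpi(H)^2\,dH\le C\,s\,r^{d-1}.
\end{equation}
We will show that $\check\Phi$ is very small on $Z$.

\emph{Step 1: reduction to the Radon transform.} Put $\lambda_\nu:=\Ind_{P\cap L}^L(\sigma\otimes e^{i\nu})$. Induction in stages identifies $I_\nu$ with $\Ind_Q^G(\lambda_\nu)$, by a unitary map that does not depend on $\nu$. Let
\[
D:=\{x\in L\mid\theta(H_Q(x))>r-s\},
\]
and write $I_\nu(h)=F_1(\nu)+F_2(\nu)$ by splitting the integral \eqref{kernel} over $D$ and $L\setminus D$. The operator $\lambda_\nu(x)$ depends on $\nu$ through factors $e^{i\langle\nu,H\rangle}$ in which $H\in\fa_P$ projects to $H_Q(x)$. For such $H$ we have $\theta(H)=\theta(H_Q(x))$, since $\theta_P\in\fa_Q$. So the inverse Fourier transform of $\Psi F_2$ is supported where $\theta\le r_1-s$, and it vanishes on $Z$.

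By Theorem \ref{Planch}(2) and (3) and the rapid decrease of $\chi$, the function $|\Psi|^2$ is bounded by a multiple of the Plancherel density of $L$. The Plancherel inequality for $L$, applied to the kernel of $F_1$ for each $(k_1,k_2)$, gives
\[
\int_Z\|\check\Phi(H)\|^2\,dH\le\int|\Psi(\nu)|^2\|F_1(\nu)\|^2\,d\nu\le C\int_{K\times D\times K}|\cR_Qh|^2.
\]

\emph{Step 2: the fibres over $D$ are small.} Let $\bar Q$ be the opposite parabolic subgroup. We use two standard facts (see \cite[Chapters V and VII]{Kn}). For $u\in N_Q$, the vector $H_{\bar Q}(u)$ lies in the cone spanned by the roots of $(Q,A_Q)$. Moreover $\int_{N_Q}e^{-2\rho_Q(H_{\bar Q}(u))}\,du<\infty$. On that cone $2\rho_Q\le C_2\theta$ for some $C_2>0$, because $\theta_P\in\fa_Q^+$.

Now $H_{\bar Q}(xu)=H_Q(x)+H_{\bar Q}(u)$. If $x\in D$ and $\br(xu)<r+1$, Lemma \ref{proj} therefore gives $\theta(H_{\bar Q}(u))<s+1$. So these $u$ form a set of measure at most $V:=Ce^{C_2s}$.

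\emph{Step 3: the estimate on $Z$.} For $x\in D$ and $u\in N_Q$, Lemma \ref{proj} gives $\br(xu)>r-s$. So on $K\times D\times K$ we may replace $h$ by its restriction $h_1$ to $G\setminus G_{<r-s}$, which has the same $K$-types. By \eqref{first}, and by Proposition \ref{upper} if $r-s<1$,
\[
\|h_1\|_2^2=\cM_T(r)-\cM_T(r-s)\le C\ell\,r^{d-1}.
\]
Lemma \ref{radon} and \eqref{bigj} now give
\[
\int_Z\|\check\Phi(H)\|^2\,dH\le Ce^{C_2s-\epsilon\ell}\,\ell\,r^{d-1}.
\]
Choose $s:=\min\{r,\ \ell,\ \epsilon\ell/(2C_2)\}$. By \eqref{layer} and the Cauchy--Schwarz inequality,
\[
\int_Z|\varpi(H)|\,\|\check\Phi(H)\|\,dH\le C\ell e^{-\epsilon\ell/4}r^{d-1}\le Cr^{d-1}.
\]

\emph{Step 4: conclusion.} Insert this in \eqref{L1}. On $r_1B_P\setminus Z$, use the Cauchy--Schwarz inequality with \eqref{L2} and \eqref{layer}. We obtain
\[
\cM_T(r)\le\Bigl(\cM_T(r)\cdot\frac{r_1^d-c\,s\,r^{d-1}}{f}\Bigr)^{1/2}+Cr^{d-1}.
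\]
Since $\sqrt{ab}\le(a+b)/2$, it follows that $f\cM_T(r)\le r_1^d-c\,s\,r^{d-1}+Cr^{d-1}$. Finally $r_1^d\le r^d+Cr^{d-1}$ and $s\ge c\min\{r,\ell\}$.
\end{proof}

\subsection{The two-sided estimate}

\begin{proof}[Proof of Theorem \ref{Main}]
Write $\fg=\fg'\oplus\fg''$ as a sum of ideals, and pull $\pi$ back to the finite cover $G'\times G''$ of $G$. It becomes $\pi'\boxtimes\pi''$, where $\pi'$ is tempered and $\pi''$ is square-integrable. The ball of radius $r$ becomes the product of the two balls of radius $r$. Hence
\[
\mathsf A_{r,\tau}=\mathsf A'_{r,\tau}\otimes\mathsf A''_{r,\tau}.
\]
The normalisations agree, because all three operators tend to $1$. If $\fg'$ or $\fg''$ is zero, the corresponding factor is $1$.

Since $\mathbf d(\pi'')=0$, Propositions \ref{upper} and \ref{expand} give
\[
0\le\mathsf A''_{r,\tau}\le1,\qquad\|1-\mathsf A''_{r,\tau}\|_{\mathrm{op}}\le e^{C\ell(\tau)-\eta r}.
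\]
For $\pi'$, the estimate \eqref{first} and Proposition \ref{edge} give
\[
\|1-\mathsf A'_{r,\tau}\|_{\mathrm{op}}\le\frac{C\ell'(\tau)}r,\qquad 0\le\mathsf A'_{r,\tau}\le1-c\min\Bigl\{1,\frac{\ell'(\tau)}r\Bigr\}+\frac Cr.
\]

Let $C_3$ be a large constant. If $\ell(\tau)\le r/C_3$, these bounds give $\|1-\mathsf A_{r,\tau}\|_{\mathrm{op}}\le C\ell'(\tau)/r$. Otherwise this norm is at most $C$, by Proposition \ref{upper}. In both cases
\begin{equation}\label{up}
\|1-\mathsf A_{r,\tau}\|_{\mathrm{op}}\le C\,\mathsf w_{r/C_3}(\tau).
\end{equation}
If $\ell(\tau)>C_3r$, then $\mathsf A_{r,\tau}\le1/2$ by Proposition \ref{small}. Otherwise we use $\mathsf A_{r,\tau}\le\mathsf A'_{r,\tau}\otimes1$ and $\min\{1,\ell'(\tau)/r\}\ge\ell'(\tau)/(C_3r)$. In both cases
\begin{equation}\label{low}
1-\mathsf A_{r,\tau}\ge c\,\mathsf w_{C_3r}(\tau)-C/r.
\end{equation}

For unit vectors $v,w$ we have $\sum_\tau\|v_\gamma\|^2\|w_\delta\|^2=1$ and
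\[
\tfrac12\,\varepsilon_r(v,w)\le\sum_\tau\mathsf w_r(\tau)\|v_\gamma\|^2\|w_\delta\|^2\le\varepsilon_r(v,w).
\]
Part (1) now follows from \eqref{blocks}, \eqref{up} and the Cauchy--Schwarz inequality. Part (2) follows from \eqref{blocks} and \eqref{low}. A single constant serves throughout, because $\varepsilon_r$ is non-increasing in $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{rates}]
For $0<a\le1$, Theorem \ref{Main} shows that $E_r(v,w,v,w)=O(r^{-a})$ if and only if $\varepsilon_r(v,w)=O(r^{-a})$. Put $t(r):=\sum_{\ell(\gamma)>r}x_\gamma$. Then
\[
t(r)\le\varepsilon_r(v,w)\le\sum_\gamma\min\{1,\ell(\gamma)/r\}\,x_\gamma=\frac1r\int_0^rt(s)\,ds,
\]
which gives (1). If $\fg'=\fg$, then $r\varepsilon_r(v,w)$ increases to $\sum_\gamma\ell(\gamma)x_\gamma$, which gives (2). If $G$ is not compact, $\pi$ has infinitely many $K$-types. We can then choose $v$ so that $t(r)$ tends to $0$ as slowly as we wish, and (3) follows from Theorem \ref{Main}(2).
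\end{proof}

\end{document}
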